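# The twin prime and Goldbach conjectures in number fields with many exceptional units

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the ring of integers of a number field contains 51 elements whose pairwise differences are units. We prove that every nonzero element of the ring is a difference of two primes in infinitely many ways, and that every element of large norm is a sum of two primes of smaller norm. This applies to $\mathbb Z[2\cos(2\pi/53)]$ and to almost all cyclotomic fields. We also give, for every $m$, explicit $m$-tuples in a number field for which the qualitative prime tuples conjecture holds, and a binary Goldbach theorem in $\mathbb F_q[t]$ for every $q\ge53$. All results are unconditional.

## 1. Introduction

Let $K$ be a number field of degree $n$ with ring of integers $\mathcal O$. An element is *prime* if it generates a nonzero prime ideal. Write $N$ for the absolute norm, and $\|x\|=\max_\sigma|\sigma x|$, where $\sigma$ runs over the embeddings of $K$ in $\mathbb C$.

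Let $h\ne0$ lie in every prime ideal of norm 2. The twin prime conjecture for $K$, in de Polignac's general form, says that $\pi$ and $\pi+h$ are both prime for infinitely many $\pi$. The Goldbach problem asks for a representation of $h$ as a sum of two primes. See Holben and Jordan [HJ] for $\mathbb Z[i]$, and Gross and Smith [GS] for the prime tuples conjecture in general $K$.

### Previous results

Over $\mathbb Z$, bounded gaps between primes were proved by Zhang. The bounds were improved by Maynard [Ma], Tao and Polymath [Po], and in 2026 by Stadlmann [St]. These results do not identify any particular difference that occurs infinitely often.

In number fields, Castillo, Hall, Lemke Oliver, Pollack and Thompson [C+] proved that every sufficiently long admissible tuple has infinitely many translates containing $m$ primes. Rahaman [Ra] extended this to general linear forms, and Shiu [Sh] obtained record gaps in imaginary quadratic fields. Mitsui [Mi2] treated the ternary Goldbach problem, and Hinz [Hi] proved Chen's theorem in totally real fields. Kai's theorem on linear patterns of primes [K2] excludes binary problems. To my knowledge, neither the twin prime conjecture nor the binary Goldbach conjecture was known in any number field.

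In $\mathbb F_q[t]$, Sawin and Shusterman [SS] proved the twin prime asymptotic in odd characteristic $p$ when $q>685090p^2$. Gou, Wang and Xu [GWX] recently proved the twin prime and Goldbach asymptotics for all odd $q>10^{200}$. Over smaller fields, constant and monomial differences were known; see [C+, §1].

### New results

A *clique* in a ring is a set whose distinct elements differ by units. Cliques were introduced by Lenstra [Le] to construct Euclidean fields. Below, $C$ is an absolute constant.

**Theorem A.** *Suppose that $\mathcal O$ contains a clique of size 51.*

1. *For every nonzero $h\in\mathcal O$ and all $T\ge T_0(K,h)$,*
$$\#\{\pi:\ \|\pi\|\le T,\ \pi\text{ and }\pi+h\text{ are prime}\}\gg_K T^n(\log T)^{-C}.$$
*In particular, every element of $\mathcal O$ is a sum of two primes.*
2. *Every $h\in\mathcal O$ of sufficiently large norm has $\gg_K Nh\,(\log Nh)^{-C}$ representations $h=\pi+\pi'$ with $\pi,\pi'$ prime and $N\pi,N\pi'<Nh$.*

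A clique injects into every residue field, so these rings have no prime of norm 2. This is why there is no parity condition on $h$.

**Corollary.** *The conclusions of Theorem A hold:*

* *in every number field containing $\cos(2\pi/p)$ for some prime $p\ge53$, and hence in an extension of degree at most 26 of any given number field;*
* *in $\mathbb Q(\zeta_m)$ for all but $O(\log x)$ integers $m\le x$;*
* *in some number field of each degree $n\ge1227$.*

**Theorem B.** *Let $m\ge2$ and $k\ge Ce^{4m}$. Let $K$ be the splitting field of $x^k-x-1$, and let $\theta_1,\dots,\theta_m$ be any $m$ distinct roots. For every nonzero $h\in\mathbb Z$ there are infinitely many $\alpha\in\mathcal O$ for which all of*
$$\alpha-h\theta_1,\ \dots,\ \alpha-h\theta_m$$
*are prime. For $m=3$ one may take $k=41588$.*

**Theorem C.** *Let $q\ge53$ be any prime power.*

1. *For $n\ge n_0(q)$, every nonzero $h\in\mathbb F_q[t]$ of degree at most $n$ is a sum of two irreducible polynomials of degree $n$.*
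2. *Let $g\in\mathbb F_q[t]$ be monic and not an $r$th power for any prime $r\mid q-1$. Suppose that*
$$\varphi(q-1)\prod_{P\mid g}(1-q^{-\deg P})>49,$$
*where $P$ runs over monic irreducibles. If $n\ge n_0(q,g)$ is prime, both summands can be chosen to have $g$ as a primitive root.*

We obtain lower bounds, not asymptotic formulas. We impose no sign conditions at real places, and the summands in Theorem C need not be monic, whereas those of [SS] and [GWX] are. The method gives nothing new for $\mathbb Z$, whose largest clique has size 2.

### The idea

The Maynard–Tao sieve does not say which entries of a tuple will be prime. Troupe [Tr], building on Pollack [Pk], gets around this by arranging in advance that every outcome is a success. To obtain primes with primitive root $g$, he dilates the tuple by $g$ and chooses the residue class by reciprocity. He then works in prime degree, where the remaining obstructions are negligible.

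Our argument is similar, but concerns a property of *pairs*. We dilate a clique $\{u_i\}$ by the target $h$, and sieve the forms
$$\ell_i(\alpha)=\alpha-u_ih.$$
If any two values $\ell_i(\alpha),\ell_j(\alpha)$ are prime, then so are
$$\pi=\frac{\ell_i(\alpha)}{u_i-u_j}\qquad\text{and}\qquad \pi+h=\frac{\ell_j(\alpha)}{u_i-u_j}.\tag{1}$$
In Theorem B, Galois automorphisms take the place of units. Theorem C(2) also uses Troupe's reciprocity and prime degree arguments. A related use of symmetry is Entin's argument for monomial differences in [C+, Theorem 1.4].

For totally real fields with a clique of size 105, the infinitude in Theorem A(1) follows quickly from (1) and [C+]. The full results need two more things. Section 3 gives a sieve that is uniform in $h$, even when $h$ is as large as $\alpha$. Section 4 gives level of distribution $1/2$ for prime elements in every number field; the level used in [C+] decays with the number of complex places.

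## 2. Cliques: proof of the Corollary

Let $p\ge53$ be prime and $\zeta=e^{2\pi \mathrm i/p}$. For $1\le a<p$ put
$$c_a=(\zeta-\zeta^{-1})\left(\frac1{\zeta^a-1}-\frac1{\zeta-1}\right).$$
Both factors are purely imaginary, so $c_a\in\mathbb Q(\cos(2\pi/p))$. For $a\neq b$,
$$c_a-c_b=\frac{(\zeta-\zeta^{-1})(\zeta^b-\zeta^a)}{(\zeta^a-1)(\zeta^b-1)}$$
is a unit, since all four factors are associates of $1-\zeta$. As $c_1=0$, the $c_a$ are integral. They form a clique of size $p-1\ge52$.

Next, let $Q$ be the largest prime power dividing $m$. If $0<a<m/Q$, the order of $\zeta_m^a$ divides $m$ and exceeds $Q$. It is therefore not a prime power, and $1-\zeta_m^a$ is a unit. So $\{\zeta_m^a:0\le a<m/Q\}$ is a clique. Both constructions fail only if $Q$ is a power of a prime below 53 and $m/Q\le50$. There are $O(\log x)$ such $m\le x$.

Finally, let $G(x)=x\prod_{j=1}^{49}(x^j-1)$, which has degree 1226. For each $e\ge1$, Hilbert's irreducibility theorem gives $b\in\mathbb Z$ such that $G(x)(x^e+b)+1$ is irreducible. If $\theta$ is a root, then $G(\theta)$ is a unit, so $\{0,1,\theta,\dots,\theta^{49}\}$ is a clique. ∎

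Constructions of these kinds go back to [Le] and [LN].

## 3. A sieve for dilated tuples

In this section $A$ is $\mathcal O$ or $\mathbb F_q[t]$. For nonzero ideals put
$$N\mathfrak a=\#(A/\mathfrak a),\qquad \varphi(\mathfrak a)=\#(A/\mathfrak a)^\times,\qquad \delta(\mathfrak a)=\varphi(\mathfrak a)/N\mathfrak a.$$
The functions $\mu,\tau,\omega,\Lambda$ on ideals have their usual meanings. Let $\kappa$ be the residue at $s=1$ of $\zeta_A(s)=\sum N\mathfrak a^{-s}$.

### The variational input

Let $\Delta_k(a)=\{t\in[0,\infty)^k:\sum t_i\le a\}$, and write $F^{(i)}=\int_0^\infty F\,dt_i$. For $0\le\varepsilon<1$ define
$$M_{k,\varepsilon}=\sup_F\ \frac{\sum_{i=1}^k\int_{\Delta_{k-1}(1-\varepsilon)}(F^{(i)})^2}{\int F^2},$$
where $F$ runs over nonzero real $L^2$ functions supported on $\Delta_k(1+\varepsilon)$. By [Po, Theorems 3.9 and 3.13, arXiv numbering],
$$M_{50,1/25}>4,\qquad M_{41588,0}>8,\qquad M_{k,0}\ge\log k-O(1).\tag{2}$$

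### Statement

Fix distinct $u_1,\dots,u_k\in A$. Let $X\to\infty$ and put $L=\log X$. Let $W$ be the product of the prime ideals of norm at most $\log\log L$, so that $NW=L^{o(1)}$.

The following data may vary with $X$: a nonzero $h\in A$ with $Nh\le X$, a finitely supported weight $\rho:A\to[0,\infty)$, a number $Y\asymp X$, a set $\mathcal P$ of prime elements, and a class $v\bmod W$. Put $\ell_i(\alpha)=\alpha-u_ih$. We assume that the following hold uniformly.

**(H1)** For all $\mathfrak q$ and $a$, we have $\sum_{\alpha\equiv a\ (\mathfrak q)}\rho(\alpha)=Y/N\mathfrak q+O(1)$.

**(H2)** For all $i$, we have $N\ell_i(\alpha)\asymp X$ on the support of $\rho$.

**(H3)** There are numbers $P_i\sim Y/(\kappa L)$ such that the errors
$$E_i(\mathfrak q)=\max_{(a,\mathfrak q)=1}\Bigg|\sum_{\substack{\ell_i(\alpha)\in\mathcal P\\ \ell_i(\alpha)\equiv a\ (\mathfrak q)}}\rho(\alpha)-\frac{P_i}{\varphi(\mathfrak q)}\Bigg|$$
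satisfy $\sum_{N\mathfrak q\le X^\theta}E_i(\mathfrak q)\ll XL^{-B}$ for all fixed $\theta<1/2$ and $B>0$.

**(H4)** Each $\ell_i(v)$ is coprime to $W$.

**Proposition 1.** *Suppose that $M_{k,\varepsilon}>4(m-1)$. Let $\mathcal G$ be the set of $\alpha\equiv v\pmod W$ for which at least $m$ of the $\ell_i(\alpha)$ lie in $\mathcal P$. Then for large $X$,*
$$\sum_{\alpha\in\mathcal G}\rho(\alpha)\gg XL^{-C_k},$$
*where $C_k$ depends only on $k$.*

We follow the method of [Po, §§4–5]. The additional issue is that the forms $\ell_i$ coincide modulo every prime dividing $h$. We remove these primes exactly, by inclusion–exclusion.

Let $H$ be the product of the prime ideals that divide $h$ but not $W$. Put
$$V=\kappa\,\delta(WH)L,\qquad \mathcal M=\frac{Y\delta(H)}{NW\cdot V^k},\qquad \rho_0(\alpha)=\rho(\alpha)\,1_{\alpha\equiv v\ (W)}\,1_{(\alpha,H)=1}.$$
Then $\mathcal M\gg XL^{-k-1}$. For large $X$, every prime dividing some $u_i-u_j$ with $i\ne j$ divides $W$. Hence a prime dividing two of the $\ell_i(\alpha)$ must divide $WH$.

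Let $\mathcal T_r(a)$ be the real span of the products $f_1(t_1)\cdots f_r(t_r)$, where each $f_j$ is smooth on $[0,\infty)$ and supported in $[0,a_j]$, with $\sum a_j\le a$. Write $\partial f=(-1)^r\partial_1\cdots\partial_rf$. For a tuple of ideals $\mathfrak d=(\mathfrak d_j)$, put
$$\lambda_f(\mathfrak d)=f\Big(\frac{\log N\mathfrak d_1}L,\dots,\frac{\log N\mathfrak d_r}L\Big)\prod_j\mu(\mathfrak d_j).$$

**Lemma 2.** *For fixed $f,g\in\mathcal T_r(1)$,*
$$\sideset{}{'}\sum_{\mathfrak d,\mathfrak e}\frac{\lambda_f(\mathfrak d)\lambda_g(\mathfrak e)}{\prod_jN[\mathfrak d_j,\mathfrak e_j]}=V^{-r}\Big(\int\partial f\,\partial g+o(1)\Big).$$
*The dash means that $WH$ and the least common multiples $[\mathfrak d_j,\mathfrak e_j]$ are pairwise coprime. The same formula holds with $\varphi$ in place of $N$ in the denominator.*

*Proof.* By linearity, assume that $f$ and $g$ are products. Fourier inversion gives
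$$f_j(t)=\int_{\mathbb R} e^{-(1+\mathrm i\xi)t}\hat f_j(\xi)\,d\xi\qquad(t\ge0)$$
with $\hat f_j$ rapidly decreasing, and similarly for $g_j$. Put $s_j=(1+\mathrm i\xi_j)/L$ and $s_j'=(1+\mathrm i\xi_j')/L$. The sum is the integral against $\prod\hat f_j(\xi_j)\hat g_j(\xi_j')$ of
$$\mathcal E=\prod_{\mathfrak p\nmid WH}\Big(1-\frac1{N\mathfrak p}\sum_j\big(N\mathfrak p^{-s_j}+N\mathfrak p^{-s_j'}-N\mathfrak p^{-s_j-s_j'}\big)\Big).$$
We have $\mathcal E\ll L^{3r}$, so we may restrict to $|\xi_j|,|\xi_j'|\le L^{1/2}$ with an error smaller than any power of $1/L$.

Put $Z(s)=\prod_{\mathfrak p\nmid WH}(1-N\mathfrak p^{-1-s})^{-1}$. Since $\sum_{\mathfrak p\nmid W}N\mathfrak p^{-2}=o(1)$,
$$\mathcal E=(1+o(1))\prod_j\frac{Z(s_j+s_j')}{Z(s_j)Z(s_j')}.$$
Splitting at $N\mathfrak p=L$ and using $Nh\le X$ gives
$$\sum_{\mathfrak p\mid WH}\frac{\log N\mathfrak p}{N\mathfrak p}\ll\log L.$$
So for $\Re s>0$ and $s\ll L^{-1/2}$ we have, uniformly in $h$,
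$$Z(s)=\zeta_A(1+s)\prod_{\mathfrak p\mid WH}(1-N\mathfrak p^{-1-s})=(1+o(1))\frac{\kappa\,\delta(WH)}s.$$
Therefore
$$\mathcal E=(1+o(1))V^{-r}\prod_j\frac{(1+\mathrm i\xi_j)(1+\mathrm i\xi_j')}{2+\mathrm i\xi_j+\mathrm i\xi_j'}.$$
By rapid decay, the $o(1)$ contributes $o(V^{-r})$ and the integrals may be extended back to $\mathbb R$. The $j$th factor then integrates to $\int_0^\infty f_j'g_j'$, as one sees by differentiating the Fourier representations.

Using $\varphi$ in the denominator changes each Euler factor by $O(N\mathfrak p^{-2})$, which does not affect the argument. ∎

For $f\in\mathcal T_k(a)$ define
$$D_f(\alpha)=\sum_{\substack{\mathfrak d_j\mid\ell_j(\alpha),\ (\mathfrak d_j,WH)=1\\ \text{for all }j}}\lambda_f(\mathfrak d).$$
For $f\in\mathcal T_{k-1}(a)$, define $D_f^i$ in the same way using only the indices $j\ne i$. By (H2), all these sums are at most $X^{o(1)}$ in size on the support of $\rho$.

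**Lemma 3.** (a) *If $f\in\mathcal T_k(a)$ and $a<1/2$, then*
$$\sum_\alpha\rho_0D_f^2=\mathcal M\Big(\int(\partial f)^2+o(1)\Big).$$
(b) *If $f\in\mathcal T_{k-1}(a)$, $g\in\mathcal T_{k-1}(b)$ and $a+b<1/2$, then*
$$\sum_{\ell_i(\alpha)\in\mathcal P}\rho_0D_f^iD_g^i=\mathcal M\Big(\int\partial f\,\partial g+o(1)\Big).$$

*Proof.* (a) Expand the square. Only tuples satisfying the coprimality condition of Lemma 2 occur. Insert
$$1_{(\alpha,H)=1}=\sum_{\mathfrak r\mid(\alpha,H)}\mu(\mathfrak r).$$
Each inner sum now runs over one class modulo $W\mathfrak r\prod[\mathfrak d_j,\mathfrak e_j]$. By (H1), the main terms total $Y\delta(H)/NW$ times the sum in Lemma 2. The errors total at most $\tau(H)X^{2a+o(1)}$. This is $o(\mathcal M)$, since $\tau(H)\le X^{o(1)}$.

(b) We first drop the condition $(\alpha,H)=1$. If it fails and $\ell_i(\alpha)$ is prime, then $\ell_i(\alpha)$ generates a prime ideal of norm $\asymp X$ dividing $h$. There is at most one such ideal. By (H1) these $\alpha$ have total weight $O(1)$, so they contribute at most $X^{o(1)}$.

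Now expand the product. Each term places $\ell_i(\alpha)$ in one class modulo the squarefree ideal $\mathfrak q=W\prod_{j\ne i}[\mathfrak d_j,\mathfrak e_j]$. This class is invertible, by (H4) and because
$$\ell_i(\alpha)\equiv(u_j-u_i)h\pmod{[\mathfrak d_j,\mathfrak e_j]}.$$
By Lemma 2, the main terms total
$$\frac{P_i}{\varphi(W)V^{k-1}}\Big(\int\partial f\,\partial g+o(1)\Big).$$
The prefactor is asymptotic to $\mathcal M$.

All moduli satisfy $N\mathfrak q\le X^\theta$ for a fixed $\theta<1/2$, and each arises at most $(3k)^{\omega(\mathfrak q)}$ times. By (H1), $E_i(\mathfrak q)\ll X/\varphi(\mathfrak q)$. Cauchy–Schwarz therefore bounds the total error by a constant times
$$\Big(X\sum_{N\mathfrak q\le X}\frac{\mu^2(\mathfrak q)(3k)^{2\omega(\mathfrak q)}}{\varphi(\mathfrak q)}\Big)^{1/2}\Big(\sum_{N\mathfrak q\le X^\theta}E_i(\mathfrak q)\Big)^{1/2}.$$
The first sum is $O(L^{9k^2})$, so this is $o(\mathcal M)$ by (H3). ∎

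*Proof of Proposition 1.* Choose $c<1/4$ with $cM_{k,\varepsilon}>m-1$. Put $a=(1+\varepsilon)c$ and $b=(1-\varepsilon)c$, so that $a+b<1/2$.

Rescale a near-optimal function in the definition of $M_{k,\varepsilon}$ to a function $F$ on $\Delta_k(a)$. This multiplies the ratio by $c$. If $G_i$ is the restriction of $F^{(i)}$ to $\Delta_{k-1}(b)$, we obtain
$$\sum_i\int(2F^{(i)}G_i-G_i^2)>(m-1)\int F^2.\tag{3}$$

This inequality survives small $L^2$ perturbations of $F$ and the $G_i$ on their simplices. Products of smooth functions supported in boxes inside a simplex span a dense subspace of its $L^2$ space. Integrating such products from $t_j$ to $\infty$ in each variable, we may thus assume that
$$F=\partial f,\quad f\in\mathcal T_k(a),\qquad G_i=\partial g_i,\quad g_i\in\mathcal T_{k-1}(b).$$

Put $f_i=f|_{t_i=0}$, so that $\partial f_i=F^{(i)}$. If $\rho(\alpha)\neq0$ and $\ell_i(\alpha)$ is prime, then by (H2) only $\mathfrak d_i=(1)$ contributes to $D_f(\alpha)$. In that case
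$$D_f^2=(D^i_{f_i})^2\ge2D^i_{f_i}D^i_{g_i}-(D^i_{g_i})^2.$$
Lemma 3 and (3) now give
$$\sum_\alpha\rho_0D_f^2\Big(\sum_i1_{\mathcal P}(\ell_i(\alpha))-(m-1)\Big)\gg\mathcal M.$$
Hence $\sum_{\mathcal G}\rho D_f^2\gg XL^{-k-1}$.

Finally, $D_f^4\ll\sum_i\tau(\ell_i(\alpha))^{4k}$. By (H1) and (H2),
$$\sum_\alpha\rho D_f^4\ll\sum_{N\mathfrak a\asymp X}\tau(\mathfrak a)^{4k}\ll XL^{2^{4k}}.$$
Cauchy–Schwarz completes the proof. ∎

## 4. Prime elements in progressions

Put $K_\infty=K\otimes\mathbb R$, with Lebesgue measure normalized so that $\mathcal O$ has covolume 1. Let $X=T^n$ and $L=\log X$.

A *test function* is a smooth function on $K_\infty$, supported in a fixed compact subset of $K_\infty^\times$, with a fixed bound on each derivative. All estimates are uniform over such functions.

We use two consequences of Dirichlet's unit theorem. Every $\beta\in K^\times$ has an associate whose conjugates all have size $\asymp(N\beta)^{1/n}$. Also, an ideal has $O(1)$ generators in $T\operatorname{supp}\Phi$ for any test function $\Phi$.

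Characters modulo $\mathfrak q$ are characters of $(\mathcal O/\mathfrak q)^\times$, extended by zero. They need not be trivial on units. A star restricts a sum to primitive characters.

**Lemma 4.** *Let $\Phi$ be a test function.*

(a) *For all $\mathfrak q$ and $a$, we have $\sum_{\alpha\equiv a\ (\mathfrak q)}\Phi(\alpha/T)=\frac{X}{N\mathfrak q}\int\Phi+O(1)$.*

(b) *If $\chi$ is primitive modulo $\mathfrak q\ne(1)$, then $\sum_{\alpha\in\mathfrak a}\chi(\alpha)\Phi(\alpha/T)\ll (N\mathfrak q)^{1/2}$, uniformly in the ideal $\mathfrak a$.*

*Proof.* Let $\mathfrak b^*$ be the dual of an ideal $\mathfrak b$ under the trace form. Its nonzero elements have norm $\gg1/N\mathfrak b$. So distinct points of $T\mathfrak b^*$ are $\gg(X/N\mathfrak b)^{1/n}$ apart. For every $R>0$, this lattice therefore has $O(R^nN\mathfrak b/X)$ nonzero points of size at most $R$. Rapid decay of $\hat\Phi$ gives
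$$\sum_{0\ne\xi\in\mathfrak b^*}|\hat\Phi(T\xi)|\ll N\mathfrak b/X.\tag{4}$$
Poisson summation with $\mathfrak b=\mathfrak q$ proves (a).

In (b) we may assume $(\mathfrak a,\mathfrak q)=1$, since otherwise every term vanishes. With $\mathfrak b=\mathfrak{aq}$, Poisson summation expresses the sum as
$$\frac X{N\mathfrak b}\sum_{\xi\in\mathfrak b^*}\hat\Phi(T\xi)\sum_{\alpha\in\mathfrak a/\mathfrak b}\chi(\alpha)e^{2\pi\mathrm i\operatorname{Tr}(\alpha\xi)}.$$
Since $\mathfrak a/\mathfrak b\cong\mathcal O/\mathfrak q$, the inner sum is a Gauss sum. It vanishes at $\xi=0$ and has modulus at most $(N\mathfrak q)^{1/2}$. Now apply (4). ∎

The next lemma is a form of Huxley's large sieve.

**Lemma 5.** *Fix a fractional ideal $\mathfrak c$. For each $\mathfrak q$, let $\iota_{\mathfrak q}:\mathfrak c\to\mathcal O/\mathfrak q$ be a surjective $\mathcal O$-linear map. Let $M,D\ge1$, and let $(c_\beta)_{\beta\in\mathfrak c}$ be supported on $\|\beta\|\ll M^{1/n}$. Then*
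$$\sum_{N\mathfrak q\le D}\frac{N\mathfrak q}{\varphi(\mathfrak q)}\sideset{}{^*}\sum_{\chi\bmod\mathfrak q}\Big|\sum_\beta c_\beta\chi(\iota_{\mathfrak q}\beta)\Big|^2\ll(M+D^2)\sum_\beta|c_\beta|^2.$$

*Proof.* Call an additive character $\eta$ of $\mathcal O/\mathfrak q$ primitive if its kernel contains no nonzero ideal. By Gauss sums and orthogonality, the term for $\mathfrak q$ is at most
$$\sum_{\eta\text{ primitive}}\Big|\sum_\beta c_\beta\,\eta(\iota_{\mathfrak q}\beta)\Big|^2.$$
The character $\eta\circ\iota_{\mathfrak q}$ is trivial on $\mathfrak{rc}$ exactly when $\mathfrak q\mid\mathfrak r$. So distinct pairs $(\mathfrak q,\eta)$ give distinct characters of $\mathfrak c$.

Each such character corresponds to a point of $\mathfrak q^{-1}\mathfrak c^*/\mathfrak c^*$ in the torus $K_\infty/\mathfrak c^*$. Lifts of two distinct points differ by a nonzero element of $(\mathfrak{qq}')^{-1}\mathfrak c^*$. The points are therefore $\gg D^{-2/n}$ apart.

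The $n$-dimensional large sieve [Hu, Theorem 1] states that
$$\sum_\xi\Big|\sum_x c_xe^{2\pi\mathrm i x\cdot\xi}\Big|^2\ll_n(R+\lambda^{-1})^n\sum_x|c_x|^2$$
when the $\xi\in\mathbb R^n/\mathbb Z^n$ are $\lambda$-separated and $x\in\mathbb Z^n$ lies in a cube of side $R\ge1$. Apply this in a fixed basis of $\mathfrak c$. ∎

We also use Mitsui's prime number theorem [Mi1], in the form stated in [K1, §1.2]. If $\Omega\subset\{\|x\|<T\}$ is open and convex, $N\mathfrak q\le L^B$ and $(a,\mathfrak q)=1$, then
$$\sum_{\pi\in\Omega,\ \pi\equiv a\ (\mathfrak q)}\log N\pi=\frac{\operatorname{vol}\Omega}{\kappa\,\varphi(\mathfrak q)}+O(Xe^{-c\sqrt L}),\tag{5}$$
where $c=c(K,B)>0$. A test function $\Psi$ is a superposition of indicator functions of bounded boxes, with bounded total mass. So (5) also holds with the weight $\Psi(\pi/T)$, and with $X\int\Psi$ in place of the volume.

**Proposition 6.** *For a test function $\Phi$, put $P=\sum_\pi\Phi(\pi/T)$. Then $P=\frac X{\kappa L}\int\Phi+O(X/L^2)$. For fixed $\theta<1/2$ and $B>0$,*
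$$\sum_{N\mathfrak q\le X^\theta}\max_{(a,\mathfrak q)=1}\Big|\sum_{\pi\equiv a\ (\mathfrak q)}\Phi(\pi/T)-\frac P{\varphi(\mathfrak q)}\Big|\ll XL^{-B}.$$

*Proof.* We follow Vaughan's proof of the Bombieri–Vinogradov theorem. The test function
$$\Psi(y)=\frac{L\,\Phi(y)}{L+\log Ny}$$
satisfies $\Psi(\pi/T)\log N\pi=L\,\Phi(\pi/T)$. So (5) gives the formula for $P$.

Put $S(\chi)=\sum_\alpha\Lambda(\alpha)\chi(\alpha)\Psi(\alpha/T)$. Removing higher prime powers gives
$$\sum_\pi\chi(\pi)\Phi(\pi/T)=S(\chi)/L+O(X^{1/2}).$$
The primes counted have norm $\asymp X$ and so are coprime to all our moduli. On the left we may thus replace each character by the primitive character inducing it. By orthogonality and the bound $\sum_{N\mathfrak r\le X}1/\varphi(\mathfrak r)\ll L$, it suffices to prove that
$$\Sigma(D):=\sum_{D<N\mathfrak q\le2D}\frac1{\varphi(\mathfrak q)}\sideset{}{^*}\sum_{\chi\bmod\mathfrak q}|S(\chi)|\ll XL^{-B}\tag{6}$$
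for every fixed $B$ and all $1\le D\le X^\theta$.

For $D\le L^{B+2}$, this follows from (5). For larger $D$, put $U=X^{1/10}$ and use Vaughan's identity on ideals:
$$\Lambda=\Lambda_{\le U}+\mu_{\le U}*\log N-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*b,\qquad b=\Lambda_{>U}*1.$$
Here subscripts restrict the norm. The first term contributes nothing to $S(\chi)$.

For the second and third terms, apply Lemma 4(b) to $\Psi(y)$ and $\Psi(y)\log Ny$. They contribute $O(U^2D^{1/2}L)$ to $S(\chi)$, and hence $O(X^{19/20}L)$ to $\Sigma(D)$.

The last term contributes
$$\sum_{N\mathfrak a>U}\mu(\mathfrak a)\sum_{\alpha\in\mathfrak a}b(\alpha\mathfrak a^{-1})\chi(\alpha)\Psi(\alpha/T).$$
Split this into $O(L)$ pieces according to the ideal class of $\mathfrak a$ and the range $M<N\mathfrak a\le2M$, where $U\ll M\ll X/U$.

Consider one piece, and let $\mathfrak c^{-1}$ be a fixed representative of its class. For each $\mathfrak a$, choose $\beta\in\mathfrak c$ with $\mathfrak a=\beta\mathfrak c^{-1}$ and with all conjugates of size $\asymp M^{1/n}$. Then $\alpha=\beta\gamma$, where $0\ne\gamma\in\mathfrak c^{-1}$ and $\|\gamma\|\ll(X/M)^{1/n}$. Moreover $b(\alpha\mathfrak a^{-1})=b(\gamma\mathfrak c)\ll L$.

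We now separate $\beta$ and $\gamma$. For each $\mathfrak q$, choose $z\in K^\times$ with the same valuations as $\mathfrak c$ at the primes dividing $\mathfrak q$. Then
$$\chi(\beta\gamma)=\chi(\beta/z)\,\chi(z\gamma),$$
and the maps $\beta\mapsto\beta/z$ and $\gamma\mapsto z\gamma$ to $\mathcal O/\mathfrak q$ are as in Lemma 5. Fourier inversion on the group $K_\infty^\times$ writes $\Psi$ as an integral of unitary multiplicative characters, against a measure of total mass $O(1)$. This separates the variables in $\Psi(\beta\gamma/T)$.

By Cauchy–Schwarz and Lemma 5, the piece contributes
$$\ll D^{-1}(M+D^2)^{1/2}(X/M+D^2)^{1/2}X^{1/2}L$$
to $\Sigma(D)$. Altogether,
$$\Sigma(D)\ll L^2\big(X/D+X^{19/20}+DX^{1/2}\big),$$
which proves (6). ∎

## 5. Proofs of Theorems A and B

**Proposition 7.** *Fix distinct units $u_1,\dots,u_k\in\mathcal O$, and suppose that $M_{k,\varepsilon}>4(m-1)$. Let $h\in\mathcal O$ satisfy $0<Nh\le X=T^n$. Let $\Phi\ge0$ satisfy $\int\Phi\asymp1$. Suppose that $\Phi$ and all the translates $\Phi_i(y)=\Phi(y+u_ih/T)$ are test functions.*

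*Then for large $T$ there are $\gg XL^{-C_k}$ elements $\alpha\in\mathcal O\cap T\operatorname{supp}\Phi$ for which at least $m$ of the $\alpha-u_ih$ are prime.*

*Proof.* Apply Proposition 1 with $\rho(\alpha)=\Phi(\alpha/T)$, with $Y=X\int\Phi$, and with $\mathcal P$ the set of all primes. Lemma 4(a) gives (H1).

Since $\rho(\alpha)=\Phi_i(\ell_i(\alpha)/T)$, the support condition on $\Phi_i$ gives (H2), and Proposition 6 for $\Phi_i$ gives (H3).

For (H4), consider each $\mathfrak p\mid W$. Take $v\equiv1\pmod{\mathfrak p}$ if $\mathfrak p\mid h$, and $v\equiv0\pmod{\mathfrak p}$ otherwise. ∎

### Proof of Theorem A

We first normalize the clique. Choose $t\in K_\infty^\times$ such that the numbers $\operatorname{Tr}(tc)$ are distinct as $c$ runs over its 51 elements. Translate the clique so that the minimum occurs at $c=0$. The other elements $c_1,\dots,c_{50}$ are then units with $\operatorname{Tr}(tc_i)>0$.

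Put $u_i=1/c_i$. These units form a clique, because $u_i-u_j=(c_j-c_i)/(c_ic_j)$. For small $s>0$,
$$N(st-u_i)=N(1-stc_i)=1-s\operatorname{Tr}(tc_i)+O(s^2)\in(0,1).$$
So we can fix a smooth nonzero function $\Phi_0\ge0$, compactly supported in $K_\infty^\times$, such that
$$0<N(y-u_i)<1\qquad(y\in\operatorname{supp}\Phi_0,\ 1\le i\le50).\tag{7}$$
By (2), Proposition 7 is available with $k=50$ and $m=2$.

*Part 1.* Fix $h$, take $\Phi=\Phi_0$, and let $T\to\infty$. Since $u_ih/T\to0$, the $\Phi_i$ are test functions for large $T$. We obtain $\gg T^n(\log T)^{-C}$ elements $\alpha$ with $\|\alpha\|\ll_K T$ for which two of the $\ell_i(\alpha)$ are prime.

By (1), each gives primes $\pi$ and $\pi+h$ with $\|\pi\|\ll_K T$. Each $\pi$ arises from at most $50^2$ values of $\alpha$. Rescaling $T$ by a constant gives the stated bound. Finally, $h=(\pi+h)+(-\pi)$, and $0=\pi+(-\pi)$.

*Part 2.* The assertion is unchanged when $h$ is multiplied by a unit. We may therefore assume that all conjugates of $h$ have size $\asymp T$, where $T=(Nh)^{1/n}$. Then $h/T$ lies in a fixed compact subset of $K_\infty^\times$.

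Take $\Phi(y)=\Phi_0(Ty/h)$, so that $\int\Phi=\int\Phi_0$. By (7), the functions $\Phi$ and $\Phi_i(y)=\Phi_0(Ty/h+u_i)$ are test functions, uniformly in $h$. Every $\alpha$ supplied by Proposition 7 has $\alpha/h\in\operatorname{supp}\Phi_0$. Hence
$$N\ell_i(\alpha)=Nh\cdot N(\alpha/h-u_i)<Nh\qquad\text{for all }i.$$
Identity (1) now gives $\gg Nh\,(\log Nh)^{-C}$ representations $h=(\pi+h)+(-\pi)$ by primes of norm less than $Nh$. ∎

### Proof of Theorem B

The roots $u_1,\dots,u_k$ of $x^k-x-1$ are units, and the Galois group is the full symmetric group $S_k$ [Os]. By (2), the stated values of $k$ satisfy $M_{k,0}>4(m-1)$.

Apply Proposition 7 with $h$ and $\Phi$ fixed and $T\to\infty$. For some $m$-element set $I$ of indices, there are infinitely many $\alpha$ such that $\alpha-hu_i$ is prime for every $i\in I$.

Choose an automorphism $\sigma$ of $K$ carrying $\{u_i:i\in I\}$ onto $\{\theta_1,\dots,\theta_m\}$. It fixes $h$ and preserves primality. So all of $\sigma\alpha-h\theta_1,\dots,\sigma\alpha-h\theta_m$ are prime. ∎

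## 6. Proof of Theorem C

Take $A=\mathbb F_q[t]$ and $X=Y=q^n$, and let $\rho$ be the indicator function of the monic polynomials of degree $n$. Then (H1) holds, and $\kappa L=n$.

Let $h_n$ be the coefficient of $t^n$ in $h$. Choose a set $\mathcal U$ of $q-1$ elements $u\in\mathbb F_q$ for which $b_u=1-uh_n$ is nonzero. For $u\in\mathcal U$, the map $\alpha\mapsto(\alpha-uh)/b_u$ permutes the monic polynomials of degree $n$.

Any distinct $u_1,\dots,u_{50}\in\mathcal U$ form a clique and satisfy (H2). There are only finitely many such tuples, so we may let the choice depend on $h$ and $n$.

For (H4), choose $u_0\in\mathbb F_q$ outside the tuple. For each $\mathfrak p\mid W$, take
$$v\equiv1\pmod{\mathfrak p}\ \text{ if }\mathfrak p\mid h,\qquad v\equiv u_0h\pmod{\mathfrak p}\ \text{ otherwise}.\tag{8}$$

### Part 1

By Weil's theorem, each invertible class modulo $\mathfrak q$ contains
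$$\frac{X}{n\varphi(\mathfrak q)}+O\big((1+\deg\mathfrak q)X^{1/2}\big)$$
monic irreducibles of degree $n$; see [Ro, Chapter 4]. This gives (H3) with $\mathcal P$ the set of all irreducibles. Proposition 1 and identity (1) finish the proof.

### Part 2

Let $n>\deg g$ be prime, and put $\mathbb F=\mathbb F_{q^n}$. Let $P$ be irreducible of degree $n$, with a root $x\in\mathbb F$. Then $g$ is a primitive root modulo $P$ exactly when $g(x)$ is not an $r$th power in $\mathbb F$ for any prime $r\mid q^n-1$. As in [Tr], we treat the primes dividing $q-1$ separately from the rest.

Let $e$ be the greatest common divisor of the multiplicities of the irreducible factors of $g$. By hypothesis, $(e,q-1)=1$. Put
$$R(f)=\prod_{g(y)=0}f(y),$$
with roots counted with multiplicity. Over any finite extension $\mathbb F'$ of $\mathbb F_q$, this is a homomorphism from $(\mathbb F'[t]/g)^\times$ onto the group of $e$th powers in $\mathbb F'^\times$. This follows from the Chinese remainder theorem and the surjectivity of norms between finite fields.

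**Primes $r\mid q-1$.** If $P$ has leading coefficient $b$, reciprocity for resultants gives
$$\operatorname{Norm}_{\mathbb F/\mathbb F_q}g(x)=(-1)^{n\deg g}R(P/b).$$
If this element generates $\mathbb F_q^\times$, then $g(x)$ is not an $r$th power for any $r\mid q-1$.

Choose $v_0\bmod g$ uniformly at random. For each $u\in\mathcal U$, the element
$$(-1)^{n\deg g}R\big((v_0-uh)/b_u\big)$$
generates $\mathbb F_q^\times$ with probability $\delta(g)\varphi(q-1)/(q-1)$. The expected number of such $u$ is $\delta(g)\varphi(q-1)>49$. So some $v_0$ admits 50 of them, which we take as $u_1,\dots,u_{50}$.

For large $n$, every prime dividing $g$ divides $W$. Take $v\equiv v_0$ modulo these primes, and use (8) at the others. Then (H4) holds. Moreover, $R(f)$ depends only on $f$ modulo the primes dividing $g$. So when $\alpha\equiv v\pmod W$, every irreducible $\ell_i(\alpha)$ satisfies the required condition at all $r\mid q-1$.

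**The remaining primes.** Let $\mathcal R$ be the set of primes dividing $q^n-1$ but not $q-1$. Modulo each $r\in\mathcal R$, the number $q$ has order $n$. Hence $r>n$, and so $\#\mathcal R\ll n/\log n$. It follows that
$$\Delta:=\prod_{r\in\mathcal R}(1-1/r)=1-o(1),\qquad 2^{\#\mathcal R}=X^{o(1)}.\tag{9}$$

Let $\mathcal P$ be the set of irreducibles of degree $n$ modulo which $g$ is not an $r$th power for any $r\in\mathcal R$. It remains to verify (H3) for $\mathcal P$. In terms of a root $x$, its indicator function is
$$\sum_{d\mid\prod_{r\in\mathcal R}r}\frac{\mu(d)}d\sum_{\psi^d=1}\psi(g(x)),\tag{10}$$
where $\psi$ runs over characters of $\mathbb F^\times$. The coefficients have total absolute value at most $2^{\#\mathcal R}$, and the trivial character has total coefficient $\Delta$.

Let $\deg\mathfrak q\le n$, let $\chi$ be a character modulo $\mathfrak q$, and let $\psi$ occur in (10). Write $\mathcal N:\mathbb F[t]\to\mathbb F_q[t]$ for the norm. Then
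$$\Xi(f)=\psi(R(f))\,\chi(\mathcal Nf)$$
is a Dirichlet character of $\mathbb F[t]$ modulo $g\mathfrak q$.

We claim that $\Xi$ is principal only if $\psi$ and $\chi$ both are. Raising the coefficients of $f$ to the $q$th power fixes $\mathcal Nf$ and replaces $R(f)$ by $R(f)^q$. So if $\Xi$ is principal, then $\psi^{q-1}$ is trivial on the image of $R$, and $\psi^{e(q-1)}=1$. No prime in $\mathcal R$ divides $e(q-1)$, so $\psi$ is trivial. The norm $(\mathbb F[t]/\mathfrak q)^\times\to(\mathbb F_q[t]/\mathfrak q)^\times$ is surjective, because the extension is unramified. Hence $\chi$ is principal too, which proves the claim.

For a nonprincipal character $\Xi$ modulo $g\mathfrak q$, Weil's theorem gives $|\sum_{x\in\mathbb F}\Xi(t-x)|\le\deg(g\mathfrak q)X^{1/2}$. Since $R(t-x)=(-1)^{\deg g}g(x)$, we obtain
$$\sum_{x\in\mathbb F}\psi(g(x))\,\chi(\mathcal N(t-x))=X\cdot1_{\psi,\chi\text{ principal}}+O(nX^{1/2}).$$

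As $n$ is prime, the map $x\mapsto\mathcal N(t-x)$ is $n$-to-one from $\mathbb F\setminus\mathbb F_q$ onto the monic irreducibles of degree $n$. By (9), (10) and orthogonality, each invertible class modulo $\mathfrak q$ therefore contains
$$\frac{\Delta X}{n\varphi(\mathfrak q)}+O(X^{1/2+o(1)})$$
monic members of $\mathcal P$. The set $\mathcal P$ is stable under multiplication by nonzero constants, so (H3) holds with $P_i=\Delta X/n$.

Proposition 1 now gives two irreducible values $\ell_i(\alpha),\ell_j(\alpha)$ of degree $n$, both with $g$ as a primitive root. Dividing by a nonzero constant preserves these properties, so (1) completes the proof. ∎

## References

[C+] A. Castillo, C. Hall, R. J. Lemke Oliver, P. Pollack, L. Thompson, *Bounded gaps between primes in number fields and function fields*, Proc. Amer. Math. Soc. 143 (2015); arXiv:1403.5808.

[GS] R. Gross, J. H. Smith, *A generalization of a conjecture of Hardy and Littlewood to algebraic number fields*, Rocky Mountain J. Math. 30 (2000).

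[GWX] H. Gou, V. Y. Wang, M. W. Xu, *Landau's problems through ratios of L-functions*, arXiv:2611.18825.

[Hi] J. G. Hinz, *Chen's theorem in totally real algebraic number fields*, Acta Arith. 58 (1991).

[HJ] C. A. Holben, J. H. Jordan, *The twin prime problem and Goldbach's conjecture in the Gaussian integers*, Fibonacci Quart. 6 (1968).

[Hu] M. N. Huxley, *The large sieve inequality for algebraic number fields*, Mathematika 15 (1968).

[K1] W. Kai, *Notes on Mitsui's Prime Number Theorem with Siegel zeros*, arXiv:2209.11816.

[K2] W. Kai, *Linear patterns of prime elements in number fields*, arXiv:2306.16983.

[Le] H. W. Lenstra, Jr., *Euclidean number fields of large degree*, Invent. Math. 38 (1977).

[LN] A. Leutbecher, G. Niklasch, *On cliques of exceptional units and Lenstra's construction of Euclidean fields*, Lecture Notes in Math. 1380 (1989).

[Ma] J. Maynard, *Small gaps between primes*, Ann. of Math. 181 (2015).

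[Mi1] T. Mitsui, *Generalized prime number theorem*, Japan. J. Math. 26 (1956).

[Mi2] T. Mitsui, *On the Goldbach problem in an algebraic number field I, II*, J. Math. Soc. Japan 12 (1960).

[Os] H. Osada, *The Galois groups of the polynomials $X^n+aX^l+b$*, J. Number Theory 25 (1987).

[Pk] P. Pollack, *Bounded gaps between primes with a given primitive root*, Algebra Number Theory 8 (2014).

[Po] D. H. J. Polymath, *Variants of the Selberg sieve, and bounded intervals containing many primes*, Res. Math. Sci. 1 (2014); arXiv:1407.4897.

[Ra] H. Rahaman, *Primes in tuples of linear forms in number fields and function fields*, arXiv:2409.04705.

[Ro] M. Rosen, *Number Theory in Function Fields*, Springer, 2002.

[Sh] D. Shiu, *Admissible sets of integers in imaginary quadratic fields of class number 1*, arXiv:2610.34556.

[SS] W. Sawin, M. Shusterman, *On the Chowla and twin primes conjectures over $\mathbb F_q[T]$*, Ann. of Math. 196 (2022).

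[St] J. Stadlmann, *Bounded gaps between primes*, arXiv:2608.31126.

[Tr] L. Troupe, *Bounded gaps between prime polynomials with a given primitive root*, arXiv:1503.06634.
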